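\documentclass[reqno,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
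\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Tracy-Widom distribution under arbitrary dependence]{Tracy-Widom Distribution for Real Sample Covariance Matrices with Arbitrary Dependence: Extremality and a Sharp Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cQ=N^{-1}\sum_jy_jy_j^*$ be the sample covariance matrix of $N$ independent copies of an isotropic vector $y\in\R^M$, with $M$ proportional to $N$. We assume that the one-dimensional marginals of $y$ have bounded moments, and we assume nothing about the dependence of its coordinates. We prove that the type-1 Tracy-Widom distribution is an asymptotic stochastic lower bound for the largest rescaled eigenvalue of $\cQ$, for every such distribution. If the norm of $y$ is sub-critical, we give a necessary and sufficient condition for convergence to the Tracy-Widom distribution, and we find all other limits. They are convolutions of this distribution with the law of a nonnegative quadratic function of finitely many Gaussian variables.
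\end{abstract}

\maketitle

\section{Introduction}

The largest eigenvalue of a sample covariance matrix is a basic statistic for deciding whether high-dimensional data contain a signal. One whitens the observations with the covariance matrix prescribed by the null hypothesis, and compares the largest sample eigenvalue with a quantile of the Tracy-Widom distribution. This calibration comes from Gaussian data. Real data need not be Gaussian, nor linear images of independent variables. One would therefore like to know for which distributions the calibration is correct, and in which direction it errs for the others.

We study these questions for
\begin{equation}\label{Q}
\cQ:=\frac1N\sum_{j=1}^Ny_jy_j^*\,,
\end{equation}
where the $y_j$ are independent copies of a vector $y\in\R^M$ with $\E yy^*=I$, and $M$ is proportional to $N$. We assume that the marginals $v^*y$, $|v|=1$, have uniformly bounded moments. Let $\mu_1$ be the largest eigenvalue of $\cQ$, let $E_+$ and $\gamma_0$ be the centering and scaling constants of the Gaussian case, and let $F_1$ be the type-1 Tracy-Widom distribution function. We prove the following.
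\begin{itemize}
\item[(1)] Gaussian data are extremal (Theorem~\ref{thm lower}): for every such $y$,
\[
\limsup_{N\to\infty}\p\big(\gamma_0N^{2/3}(\mu_1-E_+)\le u\big)\le F_1(u)\,,\qquad(u\in\R)\,.
\]
\item[(2)] If no observation is long enough to create an outlier on its own, then $\gamma_0N^{2/3}(\mu_1-E_+)$ converges to $F_1$ if and only if an explicit number $\Theta$, computed from the fourth moments of $y$, tends to zero. If $\Theta$ stays bounded, the limits are Tracy-Widom variables plus an explicit independent shift. If $\Theta\to\infty$, the rescaled eigenvalue diverges to $+\infty$ (Theorem~\ref{thm main}).
\end{itemize}

We recall the earlier work. The Tracy-Widom limit for real white Wishart matrices is due to Johnstone~\cite{Jo}, and it was extended to independent non-Gaussian entries in several steps; see~\cite{PY}. General population covariances were treated by El Karoui~\cite{Ek} in the complex case and by Lee and Schnelli~\cite{LS} in the real case, with universality proved in~\cite{BPZ,KY}. For independent entries, a necessary and sufficient tail condition was found by Ding and Yang~\cite{DY}, following Lee and Yin~\cite{LY}.

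For dependent coordinates, Bao and Xu~\cite{BX} treated unconditional log-concave vectors. Local laws under optimal concentration of quadratic forms were proved in~\cite{FMPW,MM}. Under this hypothesis the Tracy-Widom limit was recently obtained by Chen and Lyu~\cite{CL} and by Ma, Fan and Misiakiewicz~\cite{MFM}. Ma, Yu and Zhou~\cite{MYZ} allowed in addition for fluctuations of $|y|^2$, and found the threshold $\Var|y|^2\sim N^{4/3}$ for the validity of the centering $E_+$. These three papers cover general population covariances, which we treat only after whitening; see Remark~\ref{rem nonwhite}. In the isotropic case they all require $\Var(y^*By)\le N^{o(1)}\Tr B^2$ for traceless $B$. Our criterion shows that the Tracy-Widom limit survives until $\Var(y^*By)$ reaches $(1-O(N^{-1/6}))M\Tr B^2$, which is nearly its largest possible size. Concentration of quadratic forms is thus far from necessary. The global spectrum was studied under marginal moment bounds in~\cite{Bo}, and criteria for the Marchenko-Pastur law are given in~\cite{Ya}. For matrices with independent entries and a variance profile, a mixing condition plays a role similar to our spectral gap~\cite{LZ}.

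Our proof follows the function $q(x)=x^*(z-\cQ)^{-1}x$ of a fresh observation $x=y/\sqrt N$, for real $z$ to the right of the spectrum. In the works above this function is essentially determined by $|x|$. Here it solves a nonlinear equation in $L^2$ of the law of $y$. The average of this equation involves the convex function $q/(1-q)$, so any variation of $q$ pushes the edge to the right. (Mourtada~\cite{Mo} used the same convexity to bound the risk of least squares from below.) Hence, if $\mu_1$ is near $E_+$ with positive probability, then $q$ is nearly constant on that event. But the linearized equation is driven by an asymptotically Gaussian noise, and this forces a spectral gap of order at least $N^{-1/6}$. Such a gap suffices to show that edge eigenvectors look Gaussian to a fresh observation, at the level of fourth moments. We then verify the loop equations of Bourgade and Huang~\cite{BH} at a randomly shifted edge. Their characterization was first applied to sample covariance matrices in~\cite{MFM}. We also use recursive moment estimates, as in~\cite{LS2}.

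Section~2 states the results and gives applications. Section~3 collects notation and identities. In Section~4 we deduce the theorems from three propositions. Section~5 treats the self-consistent equation and Section~6 the loop equations. The technical estimates are proved in Appendices~A, B and~C.

\section{Definitions and Main Result}

\subsection{Sample covariance matrix with dependent coordinates}

\begin{definition}\label{def}
Let $\phi:=M/N$ converge to a limit in $(0,\infty)$. Let $y\equiv y^{(N)}\in\R^M$ be a random vector such that, with constants $C_p$ independent of $N$,
\[
\E\,yy^*=I\,,\qquad\sup_{|v|=1}\E|v^*y|^p\le C_p\,,\qquad(p\ge1)\,.
\]
Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of~\eqref{Q}, and set
\[
\lambda_i:=\gamma_0N^{2/3}(\mu_i-E_+)\,,\qquad E_+:=(1+\sqrt\phi)^2\,,\qquad\gamma_0:=\phi^{1/6}(1+\sqrt\phi)^{-4/3}\,.
\]
\end{definition}

We write $\fa_1>\fa_2>\cdots$ for the points of the $\mathrm{Airy}_1$ process, the edge limit of the GOE. The law of $\fa_1$ is $F_1$.

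\subsection{Fourth moment operator}

Let $L^2$ be the space of square integrable functions of $y$, with norm $\|\cdot\|$, and let $\Pi$ be the projection onto the centered functions. With $y'$ an independent copy of $y$, define
\[
\varrho(y):=\frac{|y|^2-M}{\sqrt{MN}}\,,\qquad(Sf)(y):=\frac1M\E'\big[(y^*y')^2f(y')\big]\,,\qquad S_0:=\Pi S\Pi\,.
\]
The operator $S_0$ is nonnegative and of finite rank. Let $s_1\ge s_2\ge\cdots$ be its eigenvalues, with centered orthonormal eigenfunctions $f_k$. Equivalently,
\[
s_1=\sup_{B=B^*}\frac{\Var(y^*By)}{M\Tr B^2}\,.
\]
We shall see that $s_1\le1+C\|\varrho\|$, and that the number $k_0$ of eigenvalues larger than $1/2$ is bounded. Set $\Theta:=\infty$ if $s_1\ge1$, and otherwise
\begin{equation}\label{Theta}
\Theta:=N^{1/3}\big\|(1-S_0)^{-1}\varrho\big\|+\frac{N^{-1/6}}{1-s_1}\,.
\end{equation}
For $s_1<1$ we also define a function $\theta\in L^2$, depending on the observations, by
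\begin{equation}\label{theta}
\theta:=(1-S_0)^{-1}\Big(\varrho+\frac1{\sqrt N}\sum_{k\le k_0}\cG_kf_k\Big)\,,\qquad\cG_k:=\frac1{\sqrt N}\sum_{j=1}^Nf_k(y_j)\,.
\end{equation}

\subsection{Main result}

\begin{theorem}\label{thm lower}
For every $y$ as in Definition~\ref{def}, every $n$ and all $u_1,\dots,u_n\in\R$,
\[
\limsup_{N\to\infty}\p(\lambda_i\le u_i,\ 1\le i\le n)\le\p(\fa_i\le u_i,\ 1\le i\le n)\,.
\]
\end{theorem}

An observation with $\varrho>1$ acts as a super-critical spike in the sense of~\cite{BBP}. For the second theorem we exclude such observations.

\begin{assumption}\label{sub}
There is $c_1>0$ such that $N\,\p(\varrho>1-c_1)\to0$.
\end{assumption}

\begin{theorem}\label{thm main}
Let $y$ be as in Definition~\ref{def} and satisfy Assumption~\ref{sub}.
\begin{itemize}
\item[$i.$] The law of $\lambda_1$ converges to $F_1$ if and only if $\Theta\to0$.
\item[$ii.$] If $\Theta\to\infty$, then $\lambda_1\to+\infty$ in probability.
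\item[$iii.$] Suppose that $\Theta$ is bounded. Let $c_0:=(1+\sqrt\phi)^{2/3}\phi^{-1/3}$ and
\begin{equation}\label{zeta0}
\zeta:=c_0N^{2/3}\Big(\|\theta\|^2+\E\Big[\frac{\varrho^3}{1-\varrho};\ \varrho\le1-c_1\Big]\Big)\,.
\end{equation}
Then $(\lambda_i-\zeta)_{i\le n}$ converges in distribution to $(\fa_i)_{i\le n}$, for every $n$, and is asymptotically independent of $\zeta$. Every weak limit point of $\lambda_1$ has the law of
\[
\fa_1+b_0+\sum_{k=1}^{l}(b_k+d_kZ_k)^2\,,
\]
where $b_0\ge0$, $l<\infty$, and the $Z_k$ are independent standard Gaussians, independent of $\fa_1$.
\end{itemize}
\end{theorem}

\begin{remark}
If $s_1\le1-c$ for some $c>0$, the condition $\Theta\to0$ reduces to $\Var|y|^2=o(N^{4/3})$.
\end{remark}

\subsection{Applications}

By Theorem~\ref{thm lower}, the test of a given noise covariance that rejects when $\lambda_1$ exceeds the $(1-\alpha)$-quantile of $F_1$ has asymptotic size at least $\alpha$. No dependence structure makes it conservative. By Theorem~\ref{thm main}, the ratio statistic $(\mu_1-\mu_2)/(\mu_2-\mu_3)$ of~\cite{On} keeps its Gaussian-case limit whenever $\Theta$ is bounded, because the shift $\zeta$ cancels.

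As an example, let $M$ be even, let $\mathsf J=\diag(I_{M/2},-I_{M/2})$, and let $y$ be an equal mixture of the Gaussian laws $\mathcal N(0,I\pm b\mathsf J)$, with $0\le b\le1$. Then
\[
\Var(y^*By)=b^2(\Tr\mathsf JB)^2+2\Tr B^2+2b^2\Tr(\mathsf JB)^2\,.
\]
Hence $s_1=b^2+O(1/N)$ and $s_2=O(1/N)$. Moreover $\varrho$ is orthogonal to $f_1$ and $\|\varrho\|^2=O(1/N)$. Suppose that $N^{1/6}(1-b^2)\to\tau\in[0,\infty]$. If $\tau=\infty$, the limit of $\lambda_1$ is $F_1$, although quadratic forms do not concentrate for any fixed $b>0$. If $0<\tau<\infty$, the limit is $\fa_1+c_0Z_1^2/\tau^2$. If $\tau=0$, then $\lambda_1\to+\infty$.

\begin{remark}\label{rem nonwhite}
Whitening is essential in Theorem~\ref{thm lower}. Let $\Sigma=\Sigma_1+\Sigma_2$, where $\Sigma_1$ and $400\,\Sigma_2$ are complementary projections of ranks $N/200$ and $200N$. For Gaussian data with covariance $\Sigma$, the Gram matrix is a sum of two Wishart matrices, so
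\[
\mu_1\ge(1+200^{-1/2})^2+(200^{1/2}-1)^2/400-o(1)>1.5\,.
\]
The equal mixture of $\mathcal N(0,2\Sigma_1)$ and $\mathcal N(0,2\Sigma_2)$ has the same covariance, but for it $\mu_1\to\max(1.1^2,21^2/400)=1.21$.
\end{remark}

\section{Preliminaries}

\subsection{Notations}

We use stochastic domination~\cite{EKY}. Thus $X\prec Y$, or $X=\cO(Y)$, means that $\p(|X|>N^\epsilon Y)\le N^{-D}$ for all $\epsilon,D>0$ and large $N$. An event is negligible if its probability is $O(N^{-D})$ for all $D$. Given a parameter $L\ge1$, we write $X=\cO_L(Y)$ if $X\prec L^CY$ for an absolute constant $C$. Throughout,
\[
\psi:=N^{-1/3}\,,\qquad x:=y/\sqrt N\,,\qquad x_j:=y_j/\sqrt N\,,\qquad r:=|x|^2=\phi+\sqrt\phi\,\varrho\,.
\]
We regard elements of $L^2$ as functions of $x$, which is independent of the observations, and $x'$ denotes an independent copy of $x$. We write $\la f\ra$ for the average over $x$ and set $\la f,h\ra:=\la fh\ra$ and $\varrho_k:=\la f_k,\varrho\ra$. If $f$ also depends on the observations, $f\prec\Phi$ refers to the joint law. After the cutoffs described below, all variables have polynomially bounded moments, so such bounds pass to $\la\cdot\ra$ and to $\E$. For matrices and operators, $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the operator, Hilbert-Schmidt and trace norms.

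\subsection{Quadratic forms}

For a function $f$ let $B_f:=\E[f(x)yy^*]$. The singular value decomposition and H\"older's inequality give, for a deterministic matrix $R$ and $1<p<\infty$,
\begin{equation}\label{forms}
\|x^*Rx\|_{L^p}\le C_p\frac{\|R\|_1}N\,,\qquad\|x^*Rx'\|_{L^p}\le C_p\frac{\|R\|_2}N\,,\qquad\|B_f\|\le C_p\|f\|_{L^p}\,.
\end{equation}
We use~\eqref{forms} constantly, often without comment. Taking $p$ close to $1$, we see that $\|f\|_{L^1}\prec\Phi$ implies $\|B_f\|\prec\Phi$ when $\Phi\ge N^{-C}$.

Define $\cH_Rf(x):=x^*B_fRx$. This operator has the kernel $N(x^*x')(x'^*Rx)$, and
\begin{equation}\label{HR}
\|\cH_Rf\|_{L^p}\le C_p\|B_f\|\frac{\|R\|_1}N\,,\qquad\|\cH_R\|_2\le C\frac{\|R\|_2}{\sqrt N}\,.
\end{equation}
Since $\cH_I=\phi S$, we have
\begin{equation}\label{Sfacts}
\|S\|_2\le C\,,\qquad|Sf|\le Cr\|f\|\,,\qquad S1=1+\varrho/\sqrt\phi\,,\qquad M\la f,Sf\ra=\|B_f\|_2^2\,.
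\end{equation}
So at most $C\beta^{-2}$ of the $s_k$ exceed $\beta$. In particular $k_0\le C$, and $\|f_k\|_{L^p}\le C_p$ for $k\le k_0$. Bessel's inequality gives $B_f^2\le B_{f^2}$, whence $s_k\le\la f_k^2r\ra/\phi\le1+C\|\varrho\|$ for $k\le k_0$. The vector $(\cG_k)_{k\le k_0}$ is asymptotically standard Gaussian, and the Berry-Esseen theorem gives, for $0<\epsilon<1/4$,
\begin{equation}\label{anti}
\sup_{b\in\R}\p\big(|b+\cG_k|\le\epsilon(1+|b|)\big)\le C\epsilon+o(1)\,,\qquad(k\le k_0)\,.
\end{equation}

\subsection{Marchenko-Pastur law}

Let $g(z):=\int(z-u)^{-1}\rho_{\mathrm{MP}}(\mathrm du)$, where $\rho_{\mathrm{MP}}$ is the Marchenko-Pastur law with ratio $\phi$. Set
\[
m_0:=\phi g\,,\qquad a:=\frac1{1-m_0}\,,\qquad\sigma:=ga^2m_0\,,\qquad\omega:=\min(1,|z-E_+|^{1/2})\,.
\]
Then $g(z-a)=1$ and $g(z-a^2)=1-\sigma$. A star denotes the value at $z=E_+$. Thus
\[
a_*=1+\sqrt\phi\,,\qquad m_*=\sqrt\phi/a_*\,,\qquad\sigma_*=1\,,\qquad\gamma_0^3=m_*/a_*^3\,,\qquad g_*r-m_*=\varrho/a_*\,.
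\]
On $\{\re z\ge E_+\}$, the square-root decay of $\rho_{\mathrm{MP}}$ implies that $g$ is $1/2$-H\"older continuous, that $|g|\le g_*$, and that $c\omega\le1-|\sigma|\le C\omega$.

\subsection{Damping of long observations and Green function identities}

Let $\bar\varrho:=2+2/\sqrt\phi$, so that $\varrho>\bar\varrho$ means $r>E_++1$. Fix a constant $\varrho_*\in(0,1)$ with $(1-\varrho_*)^{-1}\ge2+\bar\varrho$. Under Assumption~\ref{sub} we also require $\varrho_*\ge1-c_1$. Put
\[
r_*:=\phi+\sqrt\phi\,\varrho_*\,,\qquad t(x):=\min(1,r_*/r)\,,\qquad Q:=\sum_jt(x_j)x_jx_j^*\le\cQ\,.
\]
Note that $g_*r_*\le1-c$. The choice of $\varrho_*$ ensures that
\begin{equation}\label{Ups}
\Upsilon(\varrho):=\frac1{1-\min(\varrho,\varrho_*)}-1-\varrho\ge c\varrho^2\,,\qquad(-\sqrt\phi\le\varrho\le\bar\varrho)\,.
\end{equation}
So damping does not destroy the convexity mentioned in the introduction. Define
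\[
G(z):=(z-Q)^{-1}\,,\qquad q(x):=x^*Gx\,,\qquad m:=\frac1N\Tr G=\la q\ra\,,\qquad A(x):=\frac t{1-tq}\,.
\]
For real $z>\|Q\|$ we replace $1/(1-u)$ in the definition of $A$ by a smooth bounded function, with bounded derivatives, that agrees with it for $0\le u\le(1+g_*r_*)/2$. In every application this changes $A$ only on a negligible event. Taking the trace, we find
\begin{equation}\label{J}
\frac1N\Tr(QG-B_AG)=(z-E_+)m-\la J\ra\,,\qquad J:=Aq-\sqrt\phi-E_+(q-m_*)\,.
\end{equation}
Where $t=1$ we have $J=E_+(q-m_*)^2/(1-q)$, and where $q=g_*r$ we have $J=a_*\Upsilon(\varrho)$.

A superscript $-$ means that the last observation is removed. We call this observation $x'$, write $\E'$ for the expectation over it, and set $\Delta X:=X-X^-$. The Sherman-Morrison formula reads
\begin{equation}\label{SM}
\Delta G=A^-(x')\,G^-x'x'^*G^-\,,\qquad t(x')\,x'^*G=A^-(x')\,x'^*G^-\,.
\end{equation}
Let $F$ be a symmetric function of the observations and let $T$ be a matrix independent of them. Put $U:=NA^-(x')\,x'^*G^-Tx'$, so that $\E'U=\Tr T(B_AG)^-$. By exchangeability $\E[F\Tr TQG]=\E[FU]$, and therefore
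\begin{equation}\label{one}
\E\big[F\Tr T(QG-B_AG)\big]=\E\big[\Delta F\,(U-\E'U)\big]-\E\big[F\Tr T\Delta(B_AG)\big]\,.
\end{equation}
Finally, let $\E_j$ be the expectation over $x_j$. Suppose that $X_j$ and $X_j^{(k)}$ are annihilated by $\E_j$, and that $X_j^{(k)}$ does not depend on $x_k$. Then
\begin{equation}\label{two}
\E X_jX_k=\E\big(X_j-X_j^{(k)}\big)\big(X_k-X_k^{(j)}\big)\,,\qquad(j\ne k)\,.
\end{equation}

\section{Random Shift of the Edge and Proof of the Main Result}

The theorems follow from the next three propositions, which may be applied along subsequences. We write $\lambda_i(\cQ)$ and $\lambda_i(Q)$ for the rescaled eigenvalues of the two matrices.

\begin{proposition}\label{prop shell}
If $\liminf\p(\lambda_1(\cQ)\le u)>0$ for some $u\in\R$, then for large $N$
\begin{equation}\label{T}
\|\varrho\|\le N^{-1/40}\,,\qquad\p(\varrho>\bar\varrho)\le C/N\,.
\end{equation}
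\end{proposition}

\begin{proposition}\label{prop gap}
If~\eqref{T} holds and $\liminf\p(\lambda_1(Q)\le u)>0$ for some $u\in\R$, then $\Theta\prec1$.
\end{proposition}

\begin{proposition}\label{prop airy}
Suppose that $\Theta\prec1$, and let
\begin{equation}\label{zeta}
\zeta:=c_0N^{2/3}\big(\|\theta\|^2+\la\Upsilon(\varrho)-\varrho^2\ra\big)\,.
\end{equation}
Then, for all bounded Lipschitz functions $\Phi$ on $\R^n$ and $h$ on $\R$,
\[
\E\big[\Phi\big((\lambda_i(Q)-\zeta)_{i\le n}\big)h(\zeta)\big]-\E\,\Phi\big((\fa_i)_{i\le n}\big)\,\E\,h(\zeta)\to0\,.
\]
\end{proposition}

We first check that the shift is nonnegative. Assume~\eqref{T} and $\Theta\prec1$. Then $\|\varrho\|,\|\theta\|\prec\psi$. By~\eqref{theta} and~\eqref{Sfacts}, also $\theta-\varrho\prec\psi$ pointwise. As $|\Upsilon(\varrho)/\varrho^2-1|\le C|\varrho|$, we get
\[
\|\theta\|^2+\la\Upsilon(\varrho)-\varrho^2\ra=\la\theta^2\,\Upsilon(\varrho)/\varrho^2\ra+\cO(\psi^3)\,.
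\]
The set $\{\varrho>\bar\varrho\}$ contributes $\cO(1/N)$ to the last average. Hence, by~\eqref{Ups},
\begin{equation}\label{pos}
\zeta\ge cN^{2/3}\|\theta\|^2-\cO(\psi)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm lower}]
Pass to a subsequence along which the probability converges to a positive limit. Proposition~\ref{prop shell} gives~\eqref{T}. Since $\lambda_i(Q)\le\lambda_i(\cQ)$, Proposition~\ref{prop gap} gives $\Theta\prec1$. By~\eqref{pos}, $\lambda_i(\cQ)\ge\lambda_i(Q)-\zeta-o(1)$ outside a negligible event. Now apply Proposition~\ref{prop airy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Under Assumption~\ref{sub}, $Q=\cQ$ with probability tending to one, and~\eqref{zeta0} and~\eqref{zeta} differ by $\cO(\psi)$. If $\Theta$ is bounded, then~\eqref{T} holds and Proposition~\ref{prop airy} applies. Up to a bounded deterministic term, $\zeta$ equals
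\[
c_0N^{2/3}\sum_{k\le k_0}\frac{(\varrho_k+N^{-1/2}\cG_k)^2}{(1-s_k)^2}\,.
\]
This gives the form of the limit points, and $b_0\ge0$ by~\eqref{pos}. Statement~$iii$ follows. If $\Theta\to0$, then $\zeta\to0$ in probability, which is one half of~$i$.

By~\eqref{anti}, for every $\epsilon>0$ there is $c>0$ such that $N^{2/3}\|\theta\|^2\ge c\,\Theta^2-o(1)$ with probability at least $1-\epsilon$, for large $N$. Suppose that $\Theta\to\infty$ but $\p(\lambda_1\le u)\ge c$ along a subsequence. Then $\Theta\prec1$ by Propositions~\ref{prop shell} and~\ref{prop gap}, and $\zeta\to\infty$ in probability by~\eqref{pos}. This contradicts Proposition~\ref{prop airy}, so~$ii$ holds. Finally, if $\Theta$ has a positive finite limit along a subsequence, then every limit point of $\zeta$ is almost surely positive, and the corresponding limit of $\lambda_1$ is not $F_1$. This completes~$i$.
\end{proof}

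\section{Self-Consistent Equation}

In Sections 5 and 6, $\mu_i$ and $\lambda_i$ refer to $Q$, and we assume $\|\varrho\|\le N^{-1/40}$.

\subsection{Preliminaries}

We start from a weak local law, proved in Appendix~A.

\begin{lemma}\label{weak}
Let $\eta:=N^{-1/200}$. Uniformly in $\re z\ge E_+$ and $\im z=\eta$, we have $q-gr\prec N^{-1/50}$. The same holds for $q^-$.
\end{lemma}

From now on $z\in[E_+,N^2]$ is real. For $z>\mu_1$ we introduce the control parameter
\[
\Gamma(z):=\frac\psi N\Tr G(z)^2+\sum_\kappa\frac{\kappa^{1/2}}N\Tr G(z+\kappa)^2\,,
\]
where $\kappa$ runs over the dyadic numbers in $[\psi^2,1]$. Write $G=\sum_\kappa G^{[\kappa]}$, where $G^{[\kappa]}$ is the spectral part with $\kappa/2<z-\mu_i\le\kappa$; the first and last pieces absorb the remaining eigenvalues. If $\Gamma(z)\le L$ with $L\ge1$, then
\begin{equation}\label{dyadic}
\|G^{[\kappa]}\|_1\le CLN\kappa^{1/2}\,,\quad\|G^{[\kappa]}\|_2^2\le CLN\kappa^{-1/2}\,,\quad\|G\|_1\le CLN\,,\quad\|G\|_2^2\le LN^2\psi^2\,.
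\end{equation}
Set
\[
\xi:=q-m_0\,,\quad\alpha:=A-a\,,\quad W:=g(QG-B_AG)\,,\quad\cW(x):=x^*Wx\,,\quad\cH:=\cH_G\,,\quad\cE:=\cH-m_0S\,.
\]
The identity $zG-1=QG$ becomes
\begin{equation}\label{sce}
G=g+gB_\alpha G+W\,,\qquad q=gr+g\cH\alpha+\cW\,.
\end{equation}
The next lemma, proved in Appendix~B, controls the terms in~\eqref{sce}.

\begin{lemma}\label{lem sce}
Let $L=N^\delta$ with $\delta>0$ small, and let $\psi\le\Lambda\le1$ be deterministic. Assume that $z\le E_++1$ or that $\Lambda\ge\|\varrho\|$. On the event
\[
\Omega(z,\Lambda):=\{\mu_1<z\,,\ \Gamma(z)\le L\,,\ \|\xi\|\le\Lambda\}
\]
the following bounds hold, uniformly in $z$.
\begin{itemize}
\item[$(a)$] $q-gr=\cO_L(N^{-1/400})$, $\|\alpha\|\prec\Lambda$, and $\la\one(t<1)\ra+\|\alpha-a^2\xi\|_{L^1}\prec\Lambda^2$.
\item[$(b)$] $\la\cW\ra=\cO_L\big(\psi\sqrt{\Lambda(\Lambda+\omega)}\big)$.
\end{itemize}
If $\Lambda\le N^{-1/4}$, then moreover:
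\begin{itemize}
\item[$(c)$] $x^*B(G-g)x=\cO_L(N^{-1/4})$ for deterministic $B$ with $\|B\|\le1$, and $\|\cE\|=\cO_L(N^{-1/16})$.
\item[$(d)$] $\|\cH^2\|_2=\cO_L(1)$ and $\|\cW\|=\cO_L(\psi)$.
\end{itemize}
If $\|\varrho\|\le\Lambda\le N^{-1/4}$, then moreover:
\begin{itemize}
\item[$(e)$] $\big\|(1-\sigma S_0)(q-m)-g\sqrt\phi\,\varrho-\Pi\cW\big\|=\cO_L(\Lambda N^{-1/16})$.
\item[$(f)$] For $k\le k_0$,
\[
(1-\sigma s_k)\la f_k,q\ra=g\sqrt\phi\,\varrho_k+\frac{\sigma s_k}{a\sqrt N}\,\cG_k+\cO_L\big(\psi N^{-1/8}|1-\sigma s_k|^{1/2}+\Lambda N^{-1/4}\big)\,.
\]
\end{itemize}
\end{lemma}

We shall use this lemma in two continuity arguments. In each, $z$ decreases along a lattice of mesh $N^{-10}$, and we discard the negligible event on which the lemma fails at some lattice point. On $\Omega(z,\Lambda)$ all quantities are $N^3$-Lipschitz in $z$, so improved bounds at one lattice point imply that $\Omega$ holds at the next. We also need the elementary inequality
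\begin{equation}\label{deriv}
\frac1N\Tr G(z)^2\le\frac2\ell\big(m(z)-m(z+\ell)\big)\,,\qquad(0<\ell\le z-\mu_1)\,.
\end{equation}

\subsection{Proof of Proposition~\ref{prop gap}}

We work on the event $\{\lambda_1\le u\}$. We claim that there, outside a negligible event,
\begin{equation}\label{claim}
\|q-m_*\|\le C\omega\,,\qquad\Gamma(z)\le C\log N\,,\qquad\text{for all $z$ with }\omega\ge L^{C_1}\psi\,,
\end{equation}
where $C_1$ is a large absolute constant. For these $z$ we have $z-\mu_1\ge(z-E_+)/2$. By~\eqref{deriv}, the first bound at all $z'\ge z$ therefore gives $N^{-1}\Tr G(z')^2\le C/\omega(z')$, and this implies the second bound at $z$.

If $z-E_+\ge\eta^{1/3}$, then $\|G(z)-G(z+\ii\eta)\|\le4\eta^{1/3}$, and the first bound follows from Lemma~\ref{weak}. For smaller $z$ we argue by continuity, with $\Lambda=L\omega$. Suppose that $\Omega(z,\Lambda)$ holds. By Lemma~\ref{lem sce}$(a)$ and~\eqref{Ups}, we have $J\ge c(q-m_*)^2$ on $\{\varrho\le\bar\varrho\}$, up to a negligible set. The set $\{\varrho>\bar\varrho\}$ contributes $\cO(1/N)$ by~\eqref{T}. So~\eqref{J} and Lemma~\ref{lem sce}$(b)$ give
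\[
c\,\|q-m_*\|^2\le(z-E_+)m+\cO_L(\psi\omega)\le C\omega^2\,.
\]
This improves the bound on $\|\xi\|$ from $L\omega$ to $C\omega$, and proves~\eqref{claim}.

Now take $\omega=L^{C_1}\psi$, so that $\|\xi\|=\cO_L(\psi)$. From~\eqref{sce} and Lemma~\ref{lem sce}$(a),(d)$ we get $\|\varrho\|=\cO_L(\psi)$. This is a deterministic conclusion, since our event has probability bounded below. We may thus apply Lemma~\ref{lem sce}$(f)$ with $\Lambda=\cO_L(\psi)$. Using $|\la f_k,q\ra|\le\|\xi\|$, we find on our event
\[
\Big|g\sqrt\phi\,\varrho_k+\frac{\sigma s_k}{a\sqrt N}\cG_k\Big|=\cO_L\big(\psi(|1-s_k|+N^{-1/4})\big)\,,\qquad(k\le k_0)\,.
\]
Choosing $\epsilon$ small in~\eqref{anti}, we conclude that
\[
|\varrho_k|+N^{-1/2}=\cO_L\big(\psi(|1-s_k|+N^{-1/4})\big)\,.
\]
Hence $|1-s_k|\ge L^{-C}N^{-1/6}$. As $s_k\le1+C\|\varrho\|$, this means $1-s_k\ge L^{-C}N^{-1/6}$. It follows that $|\varrho_k|/(1-s_k)=\cO_L(\psi)$. On the orthogonal complement of $f_1,\dots,f_{k_0}$ we have $\|(1-S_0)^{-1}\|\le2$. Thus $\Theta=\cO_L(1)$, and $\delta$ was arbitrary. \qed

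\subsection{Local law at the edge}

\begin{lemma}\label{local}
Suppose that $\Theta\prec1$, and fix $\epsilon>0$. Then $\mu_1<E_++N^\epsilon\psi^2$ outside a negligible event. Uniformly in $z\ge E_++N^\epsilon\psi^2$, we have $\Gamma(z)\prec1$ and $\|\xi\|\prec\psi$.
\end{lemma}

\begin{proof}
Let $\Lambda=L^{C_2}\psi$ and consider those $z$ with $\omega\ge L^{C_3}\psi$, where $1\ll C_2\ll C_3$ are absolute constants. Since $\mu_1\le r_*N$, the event $\Omega(z,\Lambda)$ holds at $z=N^2$. Suppose that it holds at all $z'\ge z$.

We have $1-\sigma s_k\ge1-s_k$, and $N^{-1/6}\prec1-s_k$. Apply Lemma~\ref{lem sce}$(f)$ for $k\le k_0$, and $(d),(e)$ on the orthogonal complement. This gives
\[
\|q-m\|=\cO_L(\psi+\Lambda N^{-1/16})\le\Lambda/4\,.
\]
Averaging~\eqref{sce} and using $\cH1=q$, we get $(1-\sigma)(m-m_0)=\la\cW\ra+\cO(\Lambda^2)$. So by $(b)$,
\[
|m-m_0|=\cO_L\big(\psi(\Lambda/\omega)^{1/2}+\Lambda^2/\omega\big)\le\psi\,.
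\]
These bounds hold at all $z'\ge z$. Now use~\eqref{deriv} at $z+\kappa$ with $\ell=\kappa$, and at $z$ with $\ell=L^{-1/2}\psi^2$. The latter choice is allowed by the last bound in~\eqref{dyadic}. We obtain $\Gamma(z)\le C\log N+CL^{1/2}\le L/2$. By continuity, $\Omega(z,\Lambda)$ holds on the whole range. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\section{Loop Equations}

In this section $\Theta\prec1$. Choose $R_N=N^{o(1)}$ such that $\lambda_1\le R_N$ and $|\zeta|\le R_N$ outside an event of probability $1/N$.

\subsection{Preliminaries}

We call $z=E_++\psi^2w/\gamma_0$ microscopic if $|w|\le4R_N$ and $|\im w|\ge c$. For such $z$ we put
\[
Y(w):=\frac{m(z)-m_*}{\gamma_0\psi}=\sum_i\frac1{w-\lambda_i}-\frac{m_*}{\gamma_0\psi}\,.
\]
We compare $z$ with the real point $\wh z:=E_++L^2\psi^2$, where $L=N^\delta$. Quantities evaluated at $\wh z$ carry a hat, and we set $\wh G:=0$ on the negligible event $\{\mu_1>\wh z-\psi^2\}$. By Lemma~\ref{local}, all bounds of Lemma~\ref{lem sce} hold at $\wh z$ with $\Lambda=\psi$ and with $\cO$ in place of $\cO_L$. The bound on $\Gamma$ at the point $\wh z-\kappa$, with $\kappa\sim L^2\psi^2/2$, gives
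\begin{equation}\label{hat}
\|\wh G\|_2^2\prec N^2\psi^2/L\,.
\end{equation}
For microscopic $z$ we have $|G|\le CL^2\wh G$ as matrices. Hence
\begin{equation}\label{H}
H:=G-\wh G=(\wh z-z)G\wh G\qquad\text{satisfies}\qquad\|H\|_1=\cO_L(N\psi)\,.
\end{equation}
Since $\delta$ may be taken arbitrarily small, we obtain for microscopic $z$
\begin{equation}\label{micro}
\|G\|_2\prec N\psi\,,\quad\|q-m_*\|+\|A-a_*\|\prec\psi\,,\quad q-g_*r\prec N^{-1/4}\,,\quad\Delta q\prec\psi^2\,,\quad Y\prec1\,.
\end{equation}

The following lemma is proved in Appendix~C. The term with the factor $2$ is the value for Gaussian $x$. The only trace of the actual distribution is the term $\|\theta\|^2$, which does not depend on $z$ or $z'$.

\begin{lemma}\label{cov}
There is an absolute constant $c_2>0$ with the following property. Let $F$ be a symmetric function of the observations with $F\prec1$ and $\Delta F\prec\psi$. Then, uniformly in microscopic $z$ and $z'$,
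\[
\E\big[F\la(q-m)(z),(q-m)(z')\ra\big]=\E\Big[F\Big(\frac{\|\theta\|^2}{a_*^2}+\frac2{N^2}\Tr G(z)G(z')\Big)\Big]+O(\psi^2N^{-c_2})\,.
\]
\end{lemma}

We also use the characterization of Bourgade and Huang in the following form.

\begin{theorem}[\cite{BH}; see also {\cite[Theorem 2.5]{MFM}}]\label{BHthm}
Let $Y(w)=\sum_i(w-\nu_i)^{-1}+b_N$, where $(\nu_i)$ is a finite family of real random variables depending on $N$, and $b_N\in\R$. Suppose that for every $p\ge0$, uniformly for $w,w_1,\dots,w_p$ in compact subsets of $\C\setminus\R$,
\begin{equation}\label{loop}
\E\Big[\big(Y(w)^2-Y'(w)-w\big)\prod_{b=1}^pY(w_b)+2\sum_{b=1}^p\partial_{w_b}\frac{Y(w)-Y(w_b)}{w-w_b}\prod_{l\ne b}Y(w_l)\Big]\to0\,.
\end{equation}
Then $\sum_i\delta_{\nu_i}$ converges in distribution, for the vague topology, to the $\mathrm{Airy}_1$ process.
\end{theorem}

\subsection{Proof of Proposition~\ref{prop airy}}

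Let $c_3:=\min(c_2,1/12)/4$. Take a smooth, compactly supported $\varphi\ge0$ with $\sum_{l\in\mathbb Z}\varphi(\cdot-l)=1$, and set $\varphi_l:=\varphi(N^{c_3}\zeta-l)$. By~\eqref{theta}, $\|\Delta\theta\|\prec N^{-5/6}$. Hence $\Delta\zeta\prec N^{-1/2}$ and $\Delta\varphi_l\prec N^{c_3-1/2}$.

\emph{Step 1: the loop equations.} Let $F:=\varphi_l\prod_bY(w_b)$, with microscopic parameters, and let $F_b$ be the same product without the factor $Y(w_b)$. These functions satisfy the assumptions of Lemma~\ref{cov}. By~\eqref{J} and~\eqref{one} with $T=I/N$,
\begin{equation}\label{start}
\E\big[F\big((z-E_+)m-\la J\ra\big)\big]=\E\big[\Delta F\,(U-\E'U)\big]-\E\big[F\,\Delta\la Aq\ra\big]\,,\qquad U=(Aq)^-(x')\,.
\end{equation}
We evaluate the three terms, writing $\approx$ for equality up to $O(\psi^2N^{-4c_3})$. We use
\[
\frac1{N^2}\Tr G(z)G(z_b)=-\gamma_0^2\psi^2\,\frac{Y(w)-Y(w_b)}{w-w_b}\,,\qquad K:=a_*^3\gamma_0^2\psi^2=\frac{m_*\psi^2}{\gamma_0}=\frac{a_*\psi^2}{c_0}\,.
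\]

As a function of $q$, the difference $J-a_*^3(q-m_*)^2$ has derivative $\cO(|q-m_*|^2+\one(t<1))$. At $q=g_*r$ it equals $a_*(\Upsilon(\varrho)-\varrho^2)$. So by~\eqref{micro},
\[
\la J\ra=a_*^3(m-m_*)^2+a_*^3\la(q-m)^2\ra+a_*\la\Upsilon(\varrho)-\varrho^2\ra+\cO(\psi^2N^{-1/4})\,.
\]
By Lemma~\ref{cov}, the left side of~\eqref{start} is then $\approx K\,\E[F(w-\zeta-Y^2+2Y')]$.

Next, $\Delta\la Aq\ra=a_*^2\Delta m+\cO(\psi^3)$ and $\E'\Delta m=a_*N^{-2}\Tr G^2+\cO(\psi^3)$, by~\eqref{SM} and~\eqref{micro}. So the last term of~\eqref{start}, with its sign, is $\approx K\,\E[FY']$.

Finally, $U-\E'U=a_*^2(q-m)^-(x')$ up to a function with $L^1$-norm $\cO(\psi^2)$, and
\[
\Delta F=-\sum_bF_b^-\,\frac{A^-(z_b)(x')}{\gamma_0\psi N}\,\partial_{z_b}q^-(z_b)(x')+\cO(N^{c_3-1/2})\,.
\]
Replace $A^-$ by $a_*$, integrate over $x'$, and restore the last observation. The last step costs $\cO(\psi^3)$. Lemma~\ref{cov} and Cauchy's formula in $z_b$ then give
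\[
\E\big[\Delta F\,(U-\E'U)\big]\approx2K\sum_b\E\Big[F_b\,\partial_{w_b}\frac{Y(w)-Y(w_b)}{w-w_b}\Big]\,.
\]
Altogether,
\begin{equation}\label{loop2}
\E\big[F(Y^2-Y'-w+\zeta)\big]+2\sum_b\E\Big[F_b\,\partial_{w_b}\frac{Y(w)-Y(w_b)}{w-w_b}\Big]=O(N^{-4c_3})\,.
\end{equation}

\emph{Step 2: conditioning on the shift.} Call $l$ admissible if $|l|\le2N^{c_3}R_N$ and $\E\varphi_l\ge N^{-2c_3}$. The remaining $l$ have total weight $\sum\E\varphi_l=o(1)$. Take any admissible sequence $l=l_N$, put $\zeta_0:=lN^{-c_3}$, and let $\widetilde\p$ be the probability measure with density $\varphi_l/\E\varphi_l$. Under $\widetilde\p$ we have $\zeta=\zeta_0+O(N^{-c_3})$. By~\eqref{loop2}, the function $\widetilde Y(w):=Y(w+\zeta_0)$ satisfies~\eqref{loop} under $\widetilde\p$, with error $\cO(N^{-c_3})$. So the points $\lambda_i-\zeta_0$ converge vaguely to the $\mathrm{Airy}_1$ process.

\emph{Step 3: tightness.} As in~\cite{MFM}, the loop equations also prevent points from escaping to $+\infty$. Let $w=u+\ii$ with $1\le u\le\min(R_N-\zeta_0,3R_N)$, and let $V:=\widetilde Y(w)^2-w$. The quantity $|\widetilde Y'(w)|$, and the derivatives in~\eqref{loop} for $w_b\in\{w,\bar w\}$, are bounded by $|\im\widetilde Y(w)|$. Moreover,
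\[
|\im\widetilde Y|\le Cu^{-1/2}(1+|V|)\,,\qquad|\widetilde Y|\le Cu^{1/2}+|V|^{1/2}\,.
\]
We use~\eqref{loop} with the polynomial $V\overline V^2$ in place of the product. This gives
\[
\widetilde\E|V|^4\le Cu^{-1/2}\,\widetilde\E(1+|V|)^4+C\,\widetilde\E(1+|V|)^{7/2}\,.
\]
Hence $\widetilde\E|V|^4\le C$ for $u\ge u_0$. A point in $[u,u+1]$ forces $|\im\widetilde Y|\ge1/2$, which has probability at most $Cu^{-2}$. Summing over integer $u$, we find that $\lambda_1-\zeta_0$ is tight from above under $\widetilde\p$.

Thus $(\lambda_i-\zeta_0)_{i\le n}$ converges in distribution to $(\fa_i)_{i\le n}$ under $\widetilde\p$. The sequence $l_N$ was arbitrary, so the convergence is uniform over admissible $l$. Summing over $l$ proves the proposition. \qed

\appendix

\section{Proofs of Proposition~\ref{prop shell} and Lemma~\ref{weak}}

\begin{proof}[Proof of Proposition~\ref{prop shell}]
An observation with $\varrho>\bar\varrho$ forces $\mu_1>E_++1$. So $(1-\p(\varrho>\bar\varrho))^N\ge c$, which is the second claim.

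Let $\kappa:=N^{-1/8}$, $z:=E_++2\kappa$ and $h(v):=(z-\min(v,z-\kappa))^{-1}$. Write $\cQ^{(j)}$ for $\cQ$ without the $j$-th observation. The function $h$ is $\kappa^{-2}$-Lipschitz, and scalar Lipschitz bounds hold for symmetric matrices in the Hilbert-Schmidt norm. So removing $x_k$ changes $h(\cQ)$, or $h(\cQ^{(j)})$, by at most $\sqrt M\kappa^{-2}|x_k|^2$ in trace norm. By~\eqref{forms} and~\eqref{two}, for $f\in\{1,\varrho\}$ and $B\in\{I,B_\varrho\}$, the difference
\begin{equation}\label{lln}
\frac1N\sum_jf(x_j)\,x_j^*h(\cQ^{(j)})Bx_j-\frac1N\Tr B_fh(\cQ)B
\end{equation}
has $L^2$-norm $O(\kappa^{-2}N^{-1/2})=O(N^{-1/4})$. Hence, with probability bounded below, $\mu_1\le z-\kappa$, all differences~\eqref{lln} are at most $N^{-1/5}$, and $|N^{-1}\sum_j\varrho(x_j)|\le N^{-1/5}$.

On this event $h(\cQ)$ and $h(\cQ^{(j)})$ are the Green functions $G$ and $G^{(j)}$ of $\cQ$ and $\cQ^{(j)}$ at $z$. Put $m=N^{-1}\Tr G$ and $q_j:=x_j^*G^{(j)}x_j\in[0,1)$. Then $m\le2$ by~\eqref{lln}, and $zm-\phi=N^{-1}\sum_jq_j/(1-q_j)$. As in~\eqref{J},
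\[
\frac{E_+}N\sum_j\frac{(q_j-m_*)^2}{1-q_j}=(z-E_+)m+E_+\Big(m-\frac1N\sum_jq_j\Big)\le C\kappa\,.
\]
Since $N^{-1}\sum_j(1-q_j)^{-1}\le C$, the Cauchy-Schwarz inequality gives $N^{-1}\sum_j|(1-q_j)^{-1}-a_*|\le C\sqrt\kappa$. Further, by~\eqref{lln},
\[
m_\varrho:=\frac1N\Tr B_\varrho G=\frac1N\sum_j\varrho(x_j)(q_j-m_*)+O(N^{-1/5})=\cO(\sqrt\kappa)\,.
\]
Let $b_j:=x_j^*G^{(j)}B_\varrho x_j$. Then $b_j\prec1$, because $\Tr G^{(j)}\le2N$, and $N^{-1}\sum_jb_j=m_\varrho+O(N^{-1/5})$. Therefore
\[
\sqrt\phi\,\|\varrho\|^2=\frac1N\Tr B_\varrho=zm_\varrho-\frac1N\sum_j\frac{b_j}{1-q_j}=\cO(\sqrt\kappa)\,.
\]
So $\|\varrho\|\prec N^{-1/32}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{weak}]
Let $\re z\ge E_+$ and $\im z\ge\eta$. Then $\|G\|\le1/\eta$. For every $x$, we have $(1-tq)^{-1}=1+t\,x^*(z-Q-txx^*)^{-1}x$, which is at most $C/\eta$ in modulus. By~\eqref{SM}, removing an observation changes $v^*Gv'$ by $\cO(\eta^{-3}/N)$, for unit vectors $v,v'$. With $\bar G:=\E G$, Burkholder's inequality gives
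\begin{equation}\label{burk}
v^*(G-\bar G)v'\prec\eta^{-3}N^{-1/2}\,,
\end{equation}
and the same holds for $G^-$. Let $\bar A:=t/(1-t\,x^*\bar Gx)$. We have $v^*(z\bar G-1)v'=N\,\E[A^-(x')\,v^*x'\,x'^*G^-v']$. By~\eqref{burk}, replacing $A^-$ by $\bar A$ costs $\cO(\eta^{-6}N^{-1/2})$. So, in operator norm,
\[
\bar G-g=gB_{\bar A-a}\bar G+O(N^{-1/3})\,.
\]
Put $d:=\|\bar G-g\|$. If $d$ is smaller than a constant, then $|t\,x^*\bar Gx|\le1-c$, and Taylor expansion gives
\[
|\bar A-a|\le|a|^2\phi\,d+C(1+r)^2(d^2+|\varrho|)\,.
\]
Since $\|B_f\|\le\|B_{|f|}\|$, we obtain $d\le|\sigma|d+C(d^2+N^{-1/40})$. Recall that $1-|\sigma|\ge c\eta$. By continuity in $\im z$, starting from large values, $d\le CN^{-1/40}/\eta=CN^{-1/50}$. Now use~\eqref{burk}.
\end{proof}

\section{Proof of Lemma~\ref{lem sce}}

\subsection{Proof of $(a)$}
By~\eqref{dyadic},
\[
\|G(z)-G(z+\ii\eta)\|_1\le\sum_\kappa\min(1,C\eta/\kappa)\,\|G^{[\kappa]}\|_1\le CLN\eta^{1/2}\,.
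\]
So the first bound follows from Lemma~\ref{weak}. It uses only $\mu_1<z$ and $\Gamma\le L$, and it holds likewise for $Q^-$. In particular, $tq\le g_*r_*+o(1)$ outside a negligible set. If $z\le E_++1$, it also shows that $\xi\ge c$ where $t<1$, so $\la\one(t<1)\ra\prec\Lambda^2$. If instead $\Lambda\ge\|\varrho\|$, this follows from Chebyshev's inequality. The bounds on $\alpha$ follow by Taylor expansion.

\subsection{Recursive moment estimate}
Define the cutoff
\[
\chi:=\one(\mu_1<z)\exp\big(-\Gamma/L-\|\xi\|/\Lambda\big)\,.
\]
On $\Omega(z,\Lambda)$ we have $\chi\ge\mathrm e^{-2}$. Where $\chi\ge N^{-D}$, the event $\Omega$ holds with $L$ and $\Lambda$ multiplied by $D\log N$. The region $\chi<N^{-D}$ may be discarded in expectations weighted by $\chi$, because $\|G\|\le N\Gamma^{1/2}$. So it suffices to bound the weighted moments $\E[\chi Z^{2n}]$ of each quantity $Z$. A bound obtained in this way holds wherever $\chi\ge N^{-D}$, and can be used in the subsequent estimates.

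Removing an observation lowers $\mu_1$ and $\Gamma$. Hence, if $\chi$ or $\chi^-$ is at least $N^{-D}$, then $\mu_1^-<z$ and $\Gamma^-\le DL\log N$. This event is independent of $x'$, so~$(a)$ gives $tq^-(x')\le g_*r_*+o(1)$. Then $\mu_1<z$, and~\eqref{SM} and~\eqref{dyadic} yield
\begin{equation}\label{incr}
|\Delta q|+\frac1N\big(\|\Delta G\|_1+\|\Delta(B_AG)\|_1+\|\Delta W\|_1\big)=\cO_L(\psi^2)\,.
\end{equation}
For $W$ we used $W=G-g-gB_\alpha G$. At every point $z+\kappa$, we also have
\[
\Delta\Tr G^2\prec N^{-1}\Tr G^3+N^{-2}(\Tr G^2)^2=\cO_L(\psi)\Tr G^2\,.
\]
It follows that $\Delta\chi=\chi^-\cO_L(\psi)$. From now on we drop the superscript $-$ where it does not matter.

Let $Z=\Tr TW$, with $T=B/N$ or $T=xx^*B$, where $B$ is deterministic and bounded. Apply~\eqref{one} with $F=\chi Z^{2n-1}$, absorbing the factor $g$ into $U$, and write
\begin{equation}\label{split}
\Delta F=\Delta\chi\,(Z^-)^{2n-1}+\chi\,\Delta(Z^{2n-1})\,.
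\end{equation}
Suppose that $U-\E'U$ has $L^2(x')$-norm $\cO_L(u)$, and that $\Delta Z=\cO_L(v)$ with $v\le\psi^2$. With $\bar Z:=|Z|+L^C\psi^2$, we get
\[
\E[\chi Z^{2n}]=\cO_L\Big(\E\,\chi\big[(\psi u+\psi^2)\bar Z^{2n-1}+uv\,\bar Z^{2n-2}\big]\Big)+O(N^{-D})\,.
\]
By Young's inequality,
\begin{equation}\label{rec}
Z=\cO_L\big(\psi u+\psi^2+\sqrt{uv}\big)\,.
\end{equation}

\subsection{Proofs of $(b)$ and $(c)$}
For $Z=\la\cW\ra=g(zm-\phi-\la Aq\ra)$ we have $U=gAq(x')$, so $u=\Lambda$. Since $g(z-a^2)=1-\sigma$, Taylor expansion gives $\Delta Z=(1-\sigma)\Delta m+\cO_L(\Lambda\psi^2)$. So $v=\psi^2(\omega+\Lambda)$, up to a constant, and~\eqref{rec} proves~$(b)$.

For $Z=x^*BWx$ we have $U=gNA(x')(x^*Bx')(x'^*Gx)$, so $u=\sqrt N\psi$ and $v=\psi^2$. The term $\psi u$ in~\eqref{rec} comes from the first part of~\eqref{split}, and here it can be improved to $\psi$. Indeed, the function $x'\mapsto A(x')\Delta\chi$ does not depend on $x$. Hence
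\[
\E'[U\Delta\chi]=g\,x^*BB_{A\Delta\chi}Gx=\chi^-\cO_L(\psi)\,,
\]
and similarly $\E'U=\cO_L(1)$. So $Z=\cO_L(N^{-1/4})$. Together with~\eqref{sce} and $\|B_\alpha\|\prec\Lambda$, this is the first claim of~$(c)$. In particular,
\begin{equation}\label{Ef}
\|\cE f\|=\cO_L(N^{-1/4})\|f\|\qquad\text{for deterministic }f\,.
\end{equation}

Let $\beta:=N^{-3/16}$. The span of $1$ and of the $f_k$ with $s_k>\beta$ has dimension at most $C\beta^{-2}$. By~\eqref{Ef}, the norm of $\cE$ on this span is $\cO_L(\beta^{-1}N^{-1/4})$. Let $f$ be any unit function orthogonal to the span. Then $\|Sf\|\le C\beta^{1/2}$ and $\|B_f\|_2^2\le M\beta$. In $\|B_fG^{[\kappa]}\|_1$, use the trace norm of $G^{[\kappa]}$ for $\kappa\le\beta^{2/3}$ and its Hilbert-Schmidt norm otherwise. Then~\eqref{forms} and~\eqref{dyadic} give $\|\cH f\|\le CL\beta^{1/3}$. This proves $\|\cE\|=\cO_L(N^{-1/16})$.

\subsection{Proof of $(d)$}
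Let $\cH_\kappa:=\cH_{G^{[\kappa]}}$. By~\eqref{HR} and~\eqref{dyadic},
\begin{equation}\label{Hk}
\|\cH_\kappa\|\le CL\kappa^{1/2}\,,\qquad\|\cH_\kappa\|_2\le CL\kappa^{-1/4}\,.
\end{equation}
So the Schatten $4$-norm of $\cH_\kappa$ is at most $CL\kappa^{1/8}$. Summing over $\kappa$ gives $\|\cH^2\|_2=\cO_L(1)$.

Next we show that, for bounded $\varphi$,
\begin{equation}\label{three}
\E_{x,x'}\big[\varphi(x')\,\cH(x,x')\,(x^*Gx')^2\big]=\cO_L(\psi^2)\sup|\varphi|\,,
\end{equation}
where $\cH(x,x')$ is the kernel of $\cH$. Decompose the three Green functions dyadically. The kernel $(x^*G^{[\kappa_2]}x')(x^*G^{[\kappa_3]}x')$ is positive semidefinite, by Schur's product theorem. Its trace is $\cO_L((\kappa_2\kappa_3)^{1/2})$, and its Hilbert-Schmidt norm is $\cO_L(N^{-1}(\kappa_2\kappa_3)^{-1/4})$. Pairing it with $\cH_{\kappa_1}$ and using~\eqref{Hk}, we bound each term by $\sup|\varphi|$ times
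\[
L^C\min\big\{(\kappa_1\kappa_2\kappa_3)^{1/2},\ N^{-1}(\kappa_1\kappa_2\kappa_3)^{-1/4}\big\}\le L^CN^{-2/3}\,.
\]
This proves~\eqref{three}.

Now apply~\eqref{one} with $T=xx^*$ and $F=\Phi\,\cW(x)$, where $\Phi:=\chi\|\cW\|^{2n-2}$, and average over $x$. Here $U=gA(x')\cH(x,x')$ and $\E'U=\cO_L(1)$. Put $\bar Z:=\|\cW\|+L^C\psi$. We have
\[
\Delta F=\cW^-(x)\,\Delta\Phi+\Phi\,\Delta\cW(x)\,,\qquad\Delta\Phi=\cO_L(\psi)\,\chi\bar Z^{2n-2}\,.
\]
Since $\|\cH\|=\cO_L(1)$, the first part contributes $\cO_L(\psi)\chi\bar Z^{2n-1}$. For the second part, write
\[
\Delta\cW=A(x')(x^*Gx')^2-g\,\cH\,\Delta\alpha-g\,\cH_{\Delta G}\,\alpha\,.
\]
We pair this with $\cH(x,x')$ and a bounded function of $x'$. The first term gives $\cO_L(\psi^2)$ by~\eqref{three}. In the second, $\Delta\alpha$ is a kernel of size $\cO_L(\psi^2)$, so we get $\cO_L(\psi^2)\|\cH^2\|_2$. The third gives $\cO_L(\Lambda\psi^2)\|\cH\|_2$, and $\|\cH\|_2=\cO_L(N^{1/6})$. The remaining terms of~\eqref{one} are covered by~\eqref{incr}. Therefore
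\[
\E\,\chi\|\cW\|^{2n}=\cO_L\big(\E\,\chi[\psi\bar Z^{2n-1}+\psi^2\bar Z^{2n-2}]\big)+O(N^{-D})\,,
\]
and $\|\cW\|=\cO_L(\psi)$ follows.

\subsection{Proofs of $(e)$ and $(f)$}
By~$(a)$ and~\eqref{HR}, $g\cH\alpha=\sigma S\xi+ga^2\cE\xi+\cO_L(\Lambda^2)$ in $L^2$. Also $\Pi S\xi=S_0(q-m)+O(\Lambda\|\varrho\|)$ by~\eqref{Sfacts}. Thus~\eqref{sce} gives
\begin{equation}\label{lin}
(1-\sigma S_0)(q-m)=g\sqrt\phi\,\varrho+\Pi\cW+ga^2\,\Pi\cE\xi+\cO_L(\Lambda^2)\,.
\end{equation}
With~$(c)$ this proves~$(e)$.

For~$(f)$, we pair~\eqref{lin} with $f_k$. By~\eqref{Ef}, $\la f_k,\cE\xi\ra=\la\cE f_k,\xi\ra=\cO_L(\Lambda N^{-1/4})$. It remains to estimate
\[
Z:=\la f_k,\cW\ra-gam_0s_kN^{-1/2}\cG_k\,,
\]
where $gam_0=\sigma/a$. The first term is $\Tr TW$ with $T=B_{f_k}/N$. The second is a sum over the observations, to which exchangeability applies directly. So~\eqref{rec} holds with $U=g(A\,\cH f_k-am_0s_kf_k)(x')$. Since $Sf_k-s_kf_k$ is a constant of size $O(\|\varrho\|)$, \eqref{Ef} gives $u=N^{-1/4}$. From $\cW=q-gr-g\cH\alpha$ we find
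\[
\Delta Z=\la f_k-ga^2\cH f_k,\Delta q\ra+\cO_L(\Lambda\psi^2+N^{-1})=\cO_L\big(\psi^2(|1-\sigma s_k|+N^{-1/4})\big)\,.
\]
Now~\eqref{rec} proves~$(f)$. \qed

\section{Proof of Lemma~\ref{cov}}

We keep the notation of Section~6. The exponent $\delta$ in $L=N^\delta$ will be a small absolute constant.

\subsection{Equipartition of the edge eigenvectors}

\begin{lemma}\label{que}
For deterministic real $f$ with $\la f\ra=0$ and $\|f\|\le1$, we have $\E\Tr(B_f\wh G)^2\prec N^{4/3-1/12}$.
\end{lemma}

\begin{proof}
In this proof everything is evaluated at $\wh z$. Let $R:=GB_fG$ and $\tilde q(x):=x^*Rx$. Then $\|R\|_1\prec N^{4/3}$, and~\eqref{SM} gives $\|\Delta R\|_1\prec\|G\|_2^3/N\prec N$. Let $v:=(1-\sigma S_0)^{-1}f$, so that $\|v\|\prec N^{1/6}$. We take the trace of the identity $zR-QR=B_fG$ against $B_v/N$. By~\eqref{SM},
\[
t(x')\,x'^*RB_vx'=A^-(x')\,x'^*R^-B_vx'+\big(A^2\,\tilde q\,\cH v\big)^-(x')\,.
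\]
Taking expectations and restoring the last observation, we get
\[
\E\Big[z\la v,\tilde q\ra-\frac1N\Tr B_ARB_v-\la A^2\tilde q,\cH v\ra\Big]\prec\|v\|\,.
\]
Replace $A$ by $a$, and use~\eqref{Ef} to replace $\cH v$ by $m_0Sv$. After multiplication by $g$,
\[
\E\la(1-\sigma S)v,\tilde q\ra\prec N^{1/3-1/4}\|v\|\,.
\]
Here $(1-\sigma S)v=f-\sigma\la Sv\ra$ with $\la Sv\ra\prec\psi\|v\|$, and $\la f,\tilde q\ra=N^{-1}\Tr(B_fG)^2$.
\end{proof}

Note that $\Tr(B_f\wh G)^2=\|\wh G^{1/2}B_f\wh G^{1/2}\|_2^2$. Let $H$ and $H'$ be defined by~\eqref{H} at $z$ and $z'$. Since $|G|\le CL^2\wh G$, the lemma and the Cauchy-Schwarz inequality give
\begin{equation}\label{que2}
\E\Big|\frac1N\Tr B_fH\Big|=\cO_L(\psi N^{-1/24})\,,\qquad\E\Big|\frac1{N^2}\Tr B_fHB_fH'\Big|=\cO_L(\psi^2N^{-1/12})\,.
\end{equation}

\subsection{The function $q$ at the point $\wh z$}

\begin{lemma}\label{meso}
For small $\delta$, we have $\E\|\wh q-\wh m-\theta/a_*\|^2\prec\psi^2/L$.
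\end{lemma}

\begin{proof}
We again drop the hats. Use Lemma~\ref{lem sce}$(f)$ for $k\le k_0$ and $(e)$ on the complement. Since $1-\sigma=O(L\psi)$ and $N^{-1/6}\prec1-s_1$, we obtain
\[
\|q-m-\theta/a_*\|\le2\|\cW\|+\cO_L(\psi N^{-1/24})\,.
\]
So it suffices to show that $\E\|\cW\|^2\prec\Psi^2$, where $\Psi^2:=\psi^2/L$. By~\eqref{hat}, $x^*Gx'\prec\Psi$.

Superscripts $(j)$ and $(jk)$ indicate removed observations. By~\eqref{SM} and~\eqref{incr},
\[
\cW(x)=g\sum_jX_j+\cO(\psi^2)\,,\qquad X_j:=(1-\E_j)V_j\,,\qquad V_j:=A^{(j)}(x_j)\,(x^*x_j)\,(x_j^*G^{(j)}x)\,.
\]
As $V_j\prec N^{-1/2}\Psi$, the diagonal terms contribute $\cO(\Psi^2)$ to the second moment. For the off-diagonal terms we use~\eqref{two}. Let $V_{12}$ be the change of $V_1$ when $x_2$ is removed, and write $\mathsf G:=G^{(12)}$. By~\eqref{SM},
\[
V_{12}=(x^*x_1)\big[\nu_1\,x_1^*\mathsf Gx+\nu_2\,x_2^*\mathsf Gx\big]\,,\qquad\nu_1\prec\Psi^2\,,\quad\nu_2\prec\Psi\,,
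\]
where $\nu_1$ and $\nu_2$ do not depend on $x$. The same holds for $V_{21}$, with coefficients $\nu_1'$ and $\nu_2'$.

We have $V_{12}\prec N^{-1/2}\Psi^2$ and $\E_1V_{12}\prec\Psi^2/N$. For the latter bound, the first part is $N^{-1}x^*B_{\nu_1}\mathsf Gx$, and in the second part $|\E_1[\nu_2y_1]|\prec\Psi$ by Bessel's inequality. So the terms with $\E_1$ or $\E_2$ contribute $\cO(\sqrt N\Psi^4)$ to $N^2\E X_1X_2$. The terms of $V_{12}V_{21}$ that contain $\nu_1$ or $\nu_1'$ contribute $\cO(N\Psi^5)$. Both are $\cO(\Psi^2)$. In the remaining term we integrate over $x$ first. This gives
\[
\E\big[\nu_2\nu_2'\,\cH_{\mathsf G}^2(x_1,x_2)\big]\prec\Psi^2\,,
\]
because $\|\cH_{\mathsf G}^2\|_2\prec1$ by~\eqref{Hk}.
\end{proof}

\subsection{Proof of Lemma~\ref{cov}}

Let $h:=\Pi(x^*Hx)=(q-m)-(\wh q-\wh m)$, and define $h'$ in the same way at $z'$. Then $h,h'=\cO_L(\psi)$ pointwise. We write $\simeq$ for equality up to $\cO_L(\psi^2N^{-1/72})$. The main step is to prove
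\begin{equation}\label{hh}
\E[F\la h,h'\ra]\simeq2\,\E\big[FN^{-2}\Tr HH'\big]\,.
\end{equation}

Let $\cK$ be the operator with kernel $(x^*Hx')(x^*H'x')$. Expanding in the eigenvectors of $Q$ gives $\|\cK\|_1\le CN^{-2}\|H\|_1\|H'\|_1=\cO_L(\psi^2)$. For centered $f$ we have $\la f,h'\ra=N^{-1}\Tr B_fH'$ and $\la f,\cK f\ra=N^{-2}\Tr B_fHB_fH'$. Apply~\eqref{que2} to the $O(N^{1/36})$ eigenfunctions with $s_k>N^{-1/72}$, and bound $S_0$ by $N^{-1/72}$ on their complement. With~\eqref{Sfacts}, this gives
\begin{equation}\label{small}
\E\|Sh'\|=\cO_L(\psi N^{-1/72})\,,\qquad\E\big|\Tr S\cK-N^{-2}\Tr HH'\big|\simeq0\,.
\end{equation}
By Lemma~\ref{lem sce}$(c)$ and~\eqref{H}, we also have, at each of $z$, $z'$ and $\wh z$,
\begin{equation}\label{HS}
\|\cH-m_*S\|=\cO_L(N^{-1/16})\,,\qquad\text{while}\qquad\|\cH_H\|=\cO_L(\psi)\,.
\end{equation}

Apply~\eqref{one} with $T=xx^*$ and with the test function $Fh'(x)$. Do this at $z$ and at $\wh z$, subtract, and average over $x$. On the left side,
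\[
x^*(QG-B_AG)x=(z-a_*)q-r-\cH(A-a_*)\,.
\]
The terms $\la\cH h',A-a_*\ra$ are $\simeq0$ in expectation, by~\eqref{small} and~\eqref{HS}. As $h'$ is centered and $E_+-a_*=1/g_*$, the left side is $\simeq g_*^{-1}\E[F\la h,h'\ra]$.

On the right side, the last term of~\eqref{one} is $\cO_L(\psi^3)$. The difference of the two variables $U$ is
\[
a_*\cH_H(x,x')+U_1\,,\qquad\cH_H(x,x')=\cO_L(\sqrt N\psi)\,,\qquad\|U_1\|_{L^2(x,x')}=\cO_L(\sqrt N\psi^2)\,,
\]
and its expectation over $x'$ is $\cO_L(\psi)$. Since $\Delta(Fh')=\cO_L(\psi^2)$, both $U_1$ and this expectation give terms $\simeq0$. By~\eqref{SM},
\[
\Delta(Fh')=a_*F\,(x^*H'x')\big(x^*(G(z')+\wh G)x'\big)+h'(x)\,\Delta F+\varphi(x')+U_2\,.
\]
Here $F$, $h'$ and the Green functions are evaluated without $x'$, the function $\varphi=\cO_L(\psi^2)$ does not depend on $x$, and $\|U_2\|_{L^2(x,x')}=\cO_L(\psi^3)$. We pair this with $a_*\cH_H(x,x')$. The second and third terms give $\cO_L(\psi^3)$ by~\eqref{HS}, and the fourth gives $\cO_L(\sqrt N\psi^4)$. The first gives
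\[
a_*^2\,\E\big[F\Tr\cH_{G(z')+\wh G}\,\cK\big]\simeq2a_*^2m_*\,\E[F\Tr S\cK]\simeq2a_*^2m_*\,\E\big[FN^{-2}\Tr HH'\big]\,.
\]
Since $g_*a_*^2m_*=1$, this proves~\eqref{hh}.

We now fix $\delta$ so small that the errors above are at most $\psi^2/L$. Taking $F=1$ and $z'=\bar z$ in~\eqref{hh} shows that $\E\|h\|^2\prec\psi^2$. Write
\[
\la(q-m)(z),(q-m)(z')\ra=\la h,h'\ra+\la h+h',\wh q-\wh m\ra+\|\wh q-\wh m\|^2\,.
\]
By Lemma~\ref{meso} and the Cauchy-Schwarz inequality, we may replace $\wh q-\wh m$ by $\theta/a_*$, with an error $\cO(\psi^2L^{-1/2})$ in expectation. The function $\theta$ is a combination of $k_0+1$ deterministic centered unit functions, with coefficients $\cO(\psi)$. So $\E|\la h+h',\theta\ra|\simeq0$ by~\eqref{que2}. Finally,~\eqref{hat} and~\eqref{micro} give
\[
N^{-2}\Tr HH'=N^{-2}\Tr G(z)G(z')+\cO(\psi^2L^{-1/2})\,.
\]
Together with~\eqref{hh}, this proves Lemma~\ref{cov} with $c_2=\delta/3$. \qed

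\begin{thebibliography}{99}

\bibitem{BBP} Baik, J., Ben Arous, G., P\'ech\'e, S.: \emph{Phase Transition of the Largest Eigenvalue for Nonnull Complex Sample Covariance Matrices}, Ann. Probab. \textbf{33}, 1643-1697 (2005).

\bibitem{BPZ} Bao, Z., Pan, G., Zhou, W.: \emph{Universality for the Largest Eigenvalue of Sample Covariance Matrices with General Population}, Ann. Statist. \textbf{43}, 382-421 (2015).

\bibitem{BX} Bao, Z., Xu, X.: \emph{Extreme Eigenvalues of Log-concave Ensemble}, arXiv:2212.11634.

\bibitem{Bo} Boedihardjo, M.: \emph{Sample Covariance Matrices Converge to Compound Free Poisson Distribution}, arXiv:1511.00049.

\bibitem{BH} Bourgade, P., Huang, J.: \emph{Loop Equations Characterize Random Matrix Statistics}, arXiv:2607.07617.

\bibitem{CL} Chen, G., Lyu, X.: \emph{Tracy-Widom Law for Sample Covariance Matrices under Quadratic Form Concentration}, arXiv:2610.41416.

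\bibitem{DY} Ding, X., Yang, F.: \emph{A Necessary and Sufficient Condition for Edge Universality at the Largest Singular Values of Covariance Matrices}, arXiv:1607.06873.

\bibitem{Ek} El Karoui, N.: \emph{Tracy-Widom Limit for the Largest Eigenvalue of a Large Class of Complex Sample Covariance Matrices}, Ann. Probab. \textbf{35}, 663-714 (2007).

\bibitem{EKY} Erd\H{o}s, L., Knowles, A., Yau, H.-T.: \emph{Averaging Fluctuations in Resolvents of Random Band Matrices}, Ann. Henri Poincar\'e \textbf{14}, 1837-1926 (2013).

\bibitem{FMPW} Fan, Z., Ma, R., Paquette, E., Wang, Z.: \emph{Anisotropic Local Law for Non-separable Sample Covariance Matrices}, arXiv:2602.17960.

\bibitem{Jo} Johnstone, I. M.: \emph{On the Distribution of the Largest Eigenvalue in Principal Components Analysis}, Ann. Statist. \textbf{29}, 295-327 (2001).

\bibitem{KY} Knowles, A., Yin, J.: \emph{Anisotropic Local Laws for Random Matrices}, arXiv:1410.3516.

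\bibitem{LS} Lee, J. O., Schnelli, K.: \emph{Tracy-Widom Distribution for the Largest Eigenvalue of Real Sample Covariance Matrices with General Population}, arXiv:1409.4979.

\bibitem{LS2} Lee, J. O., Schnelli, K.: \emph{Local Law and Tracy-Widom Limit for Sparse Random Matrices}, Probab. Theory Relat. Fields \textbf{171}, 543-616 (2018).

\bibitem{LY} Lee, J. O., Yin, J.: \emph{A Necessary and Sufficient Condition for Edge Universality of Wigner Matrices}, Duke Math. J. \textbf{163}, 117-173 (2014).

\bibitem{LZ} Liu, D.-Z., Zou, G.: \emph{Edge Universality for Inhomogeneous Random Matrices}, arXiv:2508.17838.

\bibitem{MFM} Ma, R., Fan, Z., Misiakiewicz, T.: \emph{Tracy-Widom-Airy Statistics at Each Spectral Edge for Sample Covariance Matrices with Non-linear Data}, arXiv:2612.21535.

\bibitem{MM} Ma, R., Misiakiewicz, T.: \emph{The Anisotropic Local Law for Sample Covariance Matrices under Quadratic-Form Concentration}, arXiv:2609.09440.

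\bibitem{MYZ} Ma, Y., Yu, L., Zhou, W.: \emph{Sample Covariance Matrices under Quadratic-Form Concentration: An Anisotropic Local Law and Tracy-Widom Fluctuations at a Random Edge}, arXiv:2612.24223.

\bibitem{Mo} Mourtada, J.: \emph{Exact Minimax Risk for Linear Least Squares, and the Lower Tail of Sample Covariance Matrices}, arXiv:1912.10754.

\bibitem{On} Onatski, A.: \emph{Testing Hypotheses about the Number of Factors in Large Factor Models}, Econometrica \textbf{77}, 1447-1479 (2009).

\bibitem{PY} Pillai, N. S., Yin, J.: \emph{Universality of Covariance Matrices}, Ann. Appl. Probab. \textbf{24}, 935-1001 (2014).

\bibitem{Ya} Yaskov, P.: \emph{The Necessary and Sufficient Conditions in the Marchenko-Pastur Theorem}, arXiv:1511.02711.

\end{thebibliography}

\end{document}
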